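\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb H^3}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\MM}{\mathbb M}
\newcommand{\dist}{\operatorname{dist}}

\title[Uniform models for acylindrical gluings]{Uniform models for gluings of \\ acylindrical $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a model for any closed hyperbolic $3$-manifold that is cut into acylindrical pieces by an incompressible surface. The model determines the metric on the universal cover up to a quasi-isometry whose constants depend only on a bound for the Euler characteristic of the boundary of a single piece. Nothing is assumed about the number of pieces, their volumes, their injectivity radii, or the gluing maps. The main step is a uniform version of Thurston's compactness theorem for acylindrical manifolds.
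\end{abstract}

\maketitle

\section{Introduction}

Thurston's hyperbolization of Haken manifolds produces a hyperbolic metric by gluing simpler pieces together. The metric arises as the fixed point of an iteration, and the proof does not say how it compares with the geometry of the pieces. A basic problem, discussed for instance in \cite{Min06,BMNS}, is to write down a \emph{model} for the metric directly from the gluing data, with uniformly bounded error. We solve this problem for acylindrical pieces, up to quasi-isometry of universal covers.

Let $N$ be a closed oriented hyperbolic $3$-manifold, and let $\Sigma\subset N$ be a nonempty closed orientable incompressible surface, possibly disconnected. We call $\Sigma$ \emph{$m$--acylindrical} if every piece $M$ obtained by cutting $N$ along $\Sigma$ is acylindrical and has $|\chi(\partial M)|\le m$. Each piece then has a unique hyperbolic metric with totally geodesic boundary. A component $S$ of $\Sigma$ inherits one hyperbolic structure from each side. Let $Q_S\cong S\times\mathbb R$ be the quasifuchsian manifold that has these structures as its conformal boundary on the corresponding sides.

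The \emph{model} $\MM$ is built from the pieces and the convex cores of the $Q_S$. For each boundary component $Y$ of each piece, take the metric product $Y\times[0,1]$, attach $Y\times\{0\}$ to $Y$, and attach $Y\times\{1\}$ to the corresponding convex core by the nearest point retraction. The result is homeomorphic to $N$. Its path metric depends only on the topology of $(N,\Sigma)$.

\begin{theorem}\label{T:model}
For every $m$ there is an $L$ with the following property. If $\Sigma\subset N$ is $m$--acylindrical, then the homeomorphism $\MM\to N$ is homotopic to a map whose lift $F\colon\widetilde\MM\to\HH$ is onto and satisfies
\[
\tfrac1L\,d(a,b)-1\le d(F(a),F(b))\le L\,d(a,b).
\]
\end{theorem}

In particular, the length of every closed geodesic of $N$, however long or short, agrees with its stable length in $\MM$ up to the factor $L$.

The main difficulty is to control the interior of a piece, which may be arbitrarily large and complicated. Thurston \cite{Thu} proved that the discrete faithful representations of an acylindrical manifold group form a compact space. The next theorem bounds the size of this space in terms of the boundary alone.

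\begin{theorem}\label{T:compact}
For every $m$ there is an $L$ with the following property. Let $M$ be a compact orientable hyperbolic $3$-manifold with nonempty totally geodesic boundary and $|\chi(\partial M)|\le m$. Then every $\pi_1$--injective map from $M$ to a complete orientable hyperbolic $3$-manifold is homotopic to an $L$--Lipschitz map.
\end{theorem}

The dependence on $m$ cannot be removed from Theorem~\ref{T:compact}, even among the covers of one manifold.

\begin{theorem}\label{T:covers}
Let $M$ be as in Theorem~\ref{T:compact}, let $\gamma\subset M$ be a primitive closed geodesic, and let $\lambda>0$. There is a finite cover $M'$ to which $\gamma$ lifts, and a convex cocompact structure on the interior of $M'$, in which the lift has length greater than $\lambda$.
\end{theorem}

\subsection*{Historical notes and future directions}

Minsky \cite{Min10} and Brock--Canary--Minsky \cite{BCM} constructed uniform biLipschitz models for Kleinian surface groups. These describe the manifolds $Q_S$, and hence the part of $\MM$ that depends on the gluing maps, in terms of curve graphs. Brock--Minsky--Namazi--Souto \cite{BMNS} constructed biLipschitz models for gluings. Their pieces need not be acylindrical, but they are drawn from a fixed finite list, and the gluing maps must be sufficiently complicated and have bounded combinatorics. Theorem~\ref{T:model} has none of these three restrictions. Brock--Bromberg--Canary--Minsky \cite{BBCM} found compact cores of controlled geometry throughout the deformation space of a fixed $M$. Their constants depend on $M$, as do those that come from Thurston's theorem.

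Previous work on constants independent of $M$ has concentrated on the skinning map, which records the geometry of the boundary subgroups. Kent \cite{Kent} bounded the diameter of its image in terms of the volume of $M$. Bounds independent of the volume were found by Kent--Minsky \cite{KM} when $\partial M$ is thick and has a deep collar, by Bromberg--Kent--Minsky \cite{BKM} along thick rays, and by Luo--Zhang \cite{LZ} for reflection groups. The skinning bound conjectured by Minsky (see \cite[Conjecture~1.1]{LZ}) is contained in one of our intermediate steps, Proposition~\ref{P:boundary}. That statement concerns only the surface subgroups, whereas Theorems~\ref{T:model} and~\ref{T:compact} control every element of the fundamental group. Kent and Minsky also expected that their constants must depend on $\chi(\partial M)$, but had no examples. Theorem~\ref{T:covers} supplies them; see Section~\ref{S:covers}.

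Our model map is of the kind that Bowditch \cite{Bow} calls universally sesquilipschitz. We do not prove that it is homotopic to a uniformly biLipschitz homeomorphism, and our constants are not effective. It would be interesting to improve on both points, and to allow pieces with essential annuli.

\subsection*{Comparison with the end-periodic case}

Our starting point is the counting argument that Field, Kent, Leininger, and Loving \cite{FKLL}, following Brock, use to bound the volume of an end-periodic mapping torus from below. They produce curves of bounded length by interpolating through simplicial hyperbolic surfaces. Irreducibility keeps these curves distinct in a cover of bounded degree \cite[Lemma~3.1]{FKLL}, and each one takes up a definite amount of room. An area argument based on Basmajian's collar \cite{Bas} makes the length bounds independent of the ambient manifold \cite[Lemma~4.1]{FKLL}.

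We make the same count at a single point of $\HH$, where the available room is known and the number of surfaces is not. Each boundary subgroup whose convex hull passes nearby contributes a loop of bounded length, and acylindricity keeps the loops distinct. So the components of the domain of discontinuity, which we call \emph{spots} after McMullen \cite{McM90}, are uniformly locally finite at every scale. An area argument then separates them from one another.

The remaining task is to compare these spots with the round spots of the totally geodesic structure. We use an energy carried by the spots, in the spirit of Schramm's transboundary extremal length \cite{Sch}, Bonk's uniformization of carpets \cite{Bonk}, and the discrete extremal length of \cite{LZ}. The usual estimates require the area of a spot to be comparable to the square of its diameter. This fails here, since a spot may be close to a dendrite. Instead we let a line take a shortcut through every spot it meets. Most spots bend back on themselves, and the shortcut skips a disk of definite size. The exceptions come from cores of Margulis tubes, and we count them with Green's identity.

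\subsection*{Outline of the paper}
Section~\ref{S:prelim} fixes notation. Section~\ref{S:packing} contains the counting and area arguments. Section~\ref{S:shelters} studies the shapes of spots, and Section~\ref{S:osc} turns this into estimates for functions. We prove Theorem~\ref{T:compact} in Section~\ref{S:length}, Theorem~\ref{T:model} in Section~\ref{S:model}, and Theorem~\ref{T:covers} in Section~\ref{S:covers}.

\section{Preliminaries}\label{S:prelim}

Fix $m$. A quantity is \emph{bounded}, or \emph{definite}, if it is bounded above, or below, by a positive constant depending only on $m$ and on the other numerical parameters of the statement at hand. We write $C$ and $c$ for such constants. A constant is \emph{absolute} if it depends on nothing.

\subsection{Visual geometry}
We use coordinates $(z,t)$ on the upper half-space $\HH$. A point $x\in\HH$ determines a round \emph{visual metric} on $\Chat$, and moving $x$ a distance $R$ changes this metric by a factor of at most $e^R$. A subset of $\Chat$ is \emph{$\delta$--visible} from $x$ if its visual diameter is at least $\delta$. We always take $\delta\le1$. A set has definite visual diameter exactly when $x$ is a bounded distance from its convex hull.

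The \emph{center} of a triple of distinct points of $\Chat$ is the center of the ideal triangle they span. A \emph{round annulus of width $w$} is a M\"obius image of $\{1\le|z|\le e^w\}$, and a connected set \emph{crosses} it if it meets both boundary circles. A continuum that crosses a round annulus has a subcontinuum that lies in the annulus and crosses it.

A Jordan domain $U$ carries its hyperbolic metric. The nearest point retraction $\pi_U$ from $U$ to the convex hull of $\partial U$ is $2$--Lipschitz \cite{EMM}.

\begin{lemma}\label{L:center}
Suppose that $w,w'\in U$ are at hyperbolic distance between $1$ and $R$, and that $k\in\partial U$. Then $\pi_U(w)$ is within $C(R)$ of the center of $(w,w',k)$.
\end{lemma}

\begin{proof}
Put $k=\infty$ and let $d$ be the Euclidean distance from $w$ to $\partial U$. By the Koebe distortion theorem, $|w-w'|$ is comparable to $d$, so the center is a bounded distance from $(w,d)$. The convex hull misses the open half-ball of radius $d$ about $w$, and contains a vertical line at distance $d$ from $w$. So $\pi_U(w)$ lies outside this half-ball, in the closed horoball at $w$ of Euclidean radius $d$. It too is a bounded distance from $(w,d)$.
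\end{proof}

\subsection{Deformations and spots}
Through Section~\ref{S:length}, $M$ is as in Theorem~\ref{T:compact}. Write $M=\widetilde M/\Gamma_0$, where $\widetilde M\subset\HH$ is convex and bounded by planes. A \emph{deformation} is a Kleinian group $\Gamma$ together with a quasiconformal homeomorphism $h$ of $\Chat$ such that $h\Gamma h^{-1}=\Gamma_0$. No constant below depends on the dilatation of $h$.

A \emph{spot} is the closure $K$ of a component of the domain of discontinuity of $\Gamma$. The sets $hK$ are pairwise disjoint closed round disks, which we call \emph{round spots}. The circle $\partial(hK)$ spans a boundary plane $\Pi_K$ of $\widetilde M$. The union of the spots has full measure \cite{Ahl}.

Write $U_K=\Chat-K$ and $\pi_K=\pi_{U_K}$. The stabilizer $\Gamma_K$ is quasifuchsian, and $U_K/\Gamma_K$ is a closed surface of area at most $2\pi m$. These surfaces, one for each orbit of spots, make up the \emph{skinning surface}. A nontrivial element of $\Gamma_K$ has its fixed points in $K$, so it stabilizes no other spot. In any Euclidean coordinate, $r(K)$ denotes the diameter of $K$, which is infinite if $\infty\in K$.

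\subsection{Bounded length loops}
The following theorem is due to Kerckhoff and Thurston \cite{KT}. See \cite[Theorem~1.1]{Fan} for a proof using Canary's interpolations of simplicial hyperbolic surfaces \cite{Can}.

\begin{theorem}\label{T:loops}
Let $H$ be a quasifuchsian group of a closed surface with $|\chi|\le m$. Every point in the convex hull of its limit set is moved a bounded distance by some nontrivial element of $H$.
\end{theorem}

We count such elements with a standard consequence of the Margulis lemma.

\begin{lemma}\label{L:margulis}
For each $R$ there is a number $P(R)$ such that, in any torsion-free Kleinian group, the elements moving a given point $x$ at most $R$ either number at most $P(R)$ or all commute.
\end{lemma}

\begin{proof}
These elements lie in a compact set of isometries. If there are enough of them, the quotient $g\ne1$ of some two is so close to the identity that $g$ and $kgk^{-1}$ move $x$ less than the Margulis constant, for every $k$ in the collection. Then each $k$ preserves the fixed set of $g$, and so lies in the maximal abelian subgroup containing $g$.
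\end{proof}

\section{Spots and packing}\label{S:packing}

\begin{lemma}[Packing]\label{L:packing}
\leavevmode
\begin{enumerate}
\item Let $H_1,\dots,H_n$ be subgroups of a torsion-free Kleinian group, each as in Theorem~\ref{T:loops}. If their limit sets are pairwise disjoint and $\delta$--visible from $x$, then $n\le C(\delta)$.
\item At most $C(\delta)$ spots are $\delta$--visible from any point.
\item At most $C(A)$ spots with $r(K)\ge r$ meet a Euclidean disk of radius $Ar$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{T:loops}, each $H_i$ has a nontrivial element moving $x$ a bounded distance. These elements have disjoint fixed sets, so no two commute. Lemma~\ref{L:margulis} gives (1).

If $K$ is $\delta$--visible and $\partial K$ is not $\delta/2$--visible, then $K$ contains the complement of a visual disk of radius $\delta/2$. At most one spot does so, and (2) follows from (1).

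Finally, a spot with $r(K)\ge r$ that meets $B(z,Ar)$ contains two points of $B(z,(A+1)r)$ at distance $r/2$. It has definite visual diameter from $(z,r)$, which gives (3).
\end{proof}

\begin{lemma}[Bounding the diameter]\label{L:diameter}
There is a constant $D$ such that, for any two distinct spots $K$ and $K'$, the hyperbolic diameter of $K'$ in $U_K$ is at most $D$.
\end{lemma}

\begin{proof}
Put $\infty$ in $K$, and assume that the diameter is at least $2$. Let $w\in U_K$, and let $d$ be its Euclidean distance to $K$. A $\Gamma_K$--translate of $K'$ that comes within hyperbolic distance $1$ of $w$ contains two points that are at distance $1$ from each other and at most $2$ from $w$. By the Koebe distortion theorem, it meets $B(w,Cd)$ and has Euclidean diameter at least $cd$. Lemma~\ref{L:packing} bounds the number of such translates.

Distinct elements of $\Gamma_K$ give distinct translates. The $1$--neighborhood of $K'$ therefore maps to $U_K/\Gamma_K$ with bounded multiplicity, and so has bounded area. Since $K'$ is connected, this bounds its diameter.
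\end{proof}

\begin{corollary}[Separation]\label{C:separation}
There are constants $w_0\ge1$ and $c_0>0$ such that the following hold for distinct spots $K$ and $K'$.
\begin{enumerate}
\item No round annulus of width greater than $w_0$ is crossed by both.
\item Their Euclidean distance is at least $c_0\min\{r(K),r(K')\}$.
\item The set of points from which both are $\delta$--visible has diameter at most $C(\delta)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that both cross $\{1\le|z|\le e^w\}$. For $a,b\in K$, the Koebe quarter theorem bounds the hyperbolic density of $U_K$ below by $|a-b|/(2|z-a||z-b|)$. When $2\le|z|\le e^w/2$, we may take $|a|=|z|/2$ and $|b|=2|z|$, so the density is at least $1/(6|z|)$. Hence $w-2\log2\le6D$, proving (1).

For (2), apply (1) to an annulus centered at a point of $K$ closest to $K'$. For (3), note that a connected set that is $\delta$--visible from both $(0,1)$ and $(0,e^T)$ crosses $\{C/\delta\le|z|\le\delta e^T/C\}$, with $C$ absolute, whenever this annulus is nonempty.
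\end{proof}

These statements apply in particular to $\Gamma_0$ and its round spots.

\section{Shelters and needles}\label{S:shelters}

In this section we work in a Euclidean coordinate on $\Chat$. The constants do not depend on its choice.

\subsection{The shape of a spot}

\begin{definition}
Let $K$ be a spot with $r(K)<\infty$. A \emph{$\kappa$--shelter} for $K$ is an open disk of radius $\kappa r(K)$ with the following property: each of its points lies on a horizontal segment, possibly degenerate, that has both endpoints in $K$ and meets no other spot of diameter at least $r(K)$.

We call $K$ an \emph{$\epsilon$--needle} if some primitive element of $\Gamma_K$ has translation length less than $\epsilon$ on $U_K$, and has fixed points at least $r(K)/2$ apart.
\end{definition}

\begin{proposition}\label{P:dichotomy}
For every $\epsilon>0$ there is a $\kappa=\kappa(\epsilon,m)>0$ such that every spot of finite diameter has a $\kappa$--shelter or is an $\epsilon$--needle.
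\end{proposition}

\begin{proof}
Suppose not. Then there are spots $K_n$, coming from deformations of possibly different manifolds, that are not $\epsilon$--needles and have no $1/n$--shelter. Translate and dilate so that $0\in K_n$ and $r(K_n)=1$. We pass to subsequences freely.

\emph{The limit group.}
Let $K$ be the Hausdorff limit of the $K_n$, and let $U$ be the component of $\Chat-K$ containing $\infty$. By Carath\'eodory's kernel theorem, Riemann maps $f_n\colon\mathbb D\to U_{K_n}$ with $f_n(0)=\infty$ converge to a Riemann map $f\colon\mathbb D\to U$. Put $H_n=f_n^{-1}\Gamma_{K_n}f_n$. If $a_n\in H_n$ converge to $a$, then the M\"obius maps $\hat a_n=f_na_nf_n^{-1}$ converge to a M\"obius map that extends $faf^{-1}$.

In the \emph{thick case}, the injectivity radius of $\mathbb D/H_n$ at $0$ is bounded below. The $H_n$ then converge geometrically to a torsion-free Fuchsian group $H$ of finite coarea. In the \emph{thin case}, there are primitive $a_n\in H_n$ with $d(0,a_n0)\to0$. As the $a_n$ are hyperbolic, they tend to the identity, and suitable powers converge to the elements of a hyperbolic or parabolic one-parameter group $H$.

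In both cases, $G=fHf^{-1}$ consists of limits of elements of $\Gamma_{K_n}$. It preserves $K$ and $U$, and acts freely on $U$. It has no elliptic elements, since it is either discrete and torsion-free or a nonperiodic one-parameter group.

\emph{Spirals.}
Suppose that some $g=\lim\hat a_n$ in $G$ is loxodromic with a multiplier that is not a positive real number. Let $p_n,p_n'\in K_n$ be the fixed points of $\hat a_n$, converging to those of $g$, say $p$ and $p'$. Let $\zeta_n$ be the branch of $\log\frac{z-p_n}{z-p_n'}$ on $U_{K_n}$ that vanishes at $\infty$. The maps $\zeta_n\circ f_n$ converge. We have $\zeta_n\circ\hat a_n=\zeta_n+v_n$, where $v_n$ converges to a number with nonzero real and imaginary parts.

The $\langle a_n\rangle$--translates of the segment $[0,a_n0]$ are carried by $\zeta_n\circ f_n$ to a bi-infinite path that stays uniformly close to the line $\mathbb Rv_n$. The connected set $\zeta_n(U_{K_n})$ misses the translates of this path by nonzero multiples of $2\pi i$. So it also stays uniformly close to $\mathbb Rv_n$. Along a Euclidean segment in $U_{K_n}$, the imaginary part of $\zeta_n$ varies by at most $2\pi$. The real part therefore varies by an amount bounded independently of $n$.

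Fix $0<\eta<\min\{c_0,|p-p'|/2\}$. It follows that, for some $\kappa>0$ and all large $n$, no segment in $U_{K_n}$ joins $B(p,\kappa)$ to $\partial B(p,\eta)$. So every point of $B(p,\kappa)$ lies on a horizontal segment of length at most $2\eta$ with endpoints in $K_n$. By Corollary~\ref{C:separation}(2), the disk $B(p,\kappa)$ is a shelter, a contradiction.

\emph{Circles.}
We may now assume that all nontrivial elements of $G$ are hyperbolic or parabolic.

In the thick case, $G$ is nonelementary, so its limit set lies in a circle \cite[Theorem~5.2.1]{Bea}. The limit set contains $\partial U$. Otherwise the intersection of $U$ with a neighborhood of some boundary point would embed in $U/G$, although it contains arbitrarily large hyperbolic disks. Thus the invariant continuum $\partial U$ is the whole circle, which has diameter $1$.

In both cases, for large $n$, no other spot $K'$ with $r(K')\ge1$ meets the Euclidean convex hull of $K_n$. In the thick case, $K'$ stays $c_0/2$ away from the circle $\partial U$ and is too large to lie inside it. In the thin case, if $K'$ met the closed unit disk, then its translates by the first several powers of $\hat a_n$ would violate Lemma~\ref{L:packing}(3), because $\hat a_n\to1$. So every horizontal segment with endpoints in $K_n$ is allowed in the definition of a shelter.

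We may assume that the space of subcontinua of $K_n$ converges, in the Hausdorff topology, to a family $\mathcal C$ of subcontinua of $K$. This family is $G$--invariant, and each point of $K$ lies in nondegenerate members of arbitrarily small diameter. Call a member \emph{sloped} if it does not lie in a horizontal line. Let $Z$ be the set of points each of whose neighborhoods contains a sloped member.

\begin{claim}\label{Cl:arc}
The set $Z$ does not contain all but finitely many points of a circular arc longer than a semicircle.
\end{claim}

\begin{proof}
Such an arc has the top or bottom point of its circle in its interior. So there would be a vertical strip and an open interval $J$ such that $Z$ has points strictly on both sides of the strip at every height in $J$. Choose a sloped member $\alpha$ to the left of the strip, with heights in $J$. Then choose a sloped member $\beta$ to the right, with heights interior to those of $\alpha$. Approximate $\alpha$ and $\beta$ by subcontinua of $K_n$. For large $n$, a fixed rectangle in the strip is covered by horizontal segments with endpoints in $K_n$. This gives shelters of a fixed size, a contradiction.
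\end{proof}

For $1\ne g\in G$, the $\langle g\rangle$--orbit of $\infty$ lies on an invariant line $L_g$ through the fixed points of $g$. Suppose that $\alpha\in\mathcal C$ is nondegenerate and that none of $\alpha$, $g\alpha$, $g^2\alpha$ is sloped. Then the horizontal line containing $\alpha$ passes through $g^{-1}\infty$ and $g^{-2}\infty$, so it is $L_g$.

In the thick case, given $z\in\partial U$, choose a hyperbolic $g\in G$ whose attracting fixed point is near $z$ and whose fixed points have different heights. Choose a nondegenerate $\alpha\in\mathcal C$ that misses the repelling fixed point. Since $L_g$ is not horizontal, infinitely many of the $g^k\alpha$, $k>0$, are sloped. Hence $\partial U\subset Z$, contradicting the claim.

In the thin case, $L_g$ is a single line $L$. Taking $g$ near the identity shows that $K-L\subset Z$. If $G$ were parabolic, $K$ would contain a whole circle, contradicting the claim. So $G$ is hyperbolic, with fixed points $p$ and $p'$, and each nontrivial orbit in $K$ is a segment or an arc no longer than a semicircle. Thus $K$ lies in the disk with diameter $[p,p']$, and $|p-p'|\ge1$. The fixed points of $\hat a_n$ converge to $p$ and $p'$, so $K_n$ is an $\epsilon$--needle for large $n$. This is the final contradiction.
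\end{proof}

\subsection{A potential for short curves}\label{S:potential}

Let $\gamma\in\Gamma_K$ be primitive, with translation length less than $\epsilon\le1/2$ on $U_K$. Its translation length $\ell$ in $\HH$ is at most $2\epsilon$. Choose $w\in U_K$ that is moved exactly distance $1$ by $\gamma$. By the collar lemma \cite[Chapter~4]{Bus}, the orbit $\Gamma_Kw$ is $1$--separated. Let $x_*=\pi_K(w)$, and let $x_0$ be the closest point to $x_*$ on the axis of $\gamma$.

Fix a smooth $\beta\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,1/2]$ and $0$ on $[1,\infty)$. For $x\in\HH$, put
\[
b_x=\sum_{g\in\Gamma}\beta(d(\,\cdot\,,gx)).
\]

\begin{lemma}\label{L:potential}
There is a smooth $\Gamma$--invariant function $\Phi$ on $\HH$ with $\Delta\Phi=\ell\,(b_{x_0}-b_{x_*})$, such that $|\Phi|$ and $|\nabla\Phi|$ are at most an absolute constant.
\end{lemma}

\begin{proof}
All constants in this proof are absolute. Let $n(x)$ be the number of elements of $\Gamma$ moving $x$ at most $6$.

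First suppose that $d(x,x')\le1$. Put $n=n(x)$ and $f=b_x-b_{x'}$, so that $|f|\le n$. The ball $B=B(x,3)$ maps at most $n$--to--one into $X=\HH/\Gamma$. The two bumps have equal integrals, so unfolding and the Poincar\'e inequality on $B$ give
\[
\Big|\int_Xfu\Big|\le C\|\nabla u\|_{L^2(B)}\le C\sqrt n\,\|\nabla u\|_{L^2(X)}
\]
for every function $u$ of finite Dirichlet energy on $X$. Modulo constants, these functions form a Hilbert space. So there is a $\phi$ with $\|\nabla\phi\|_{L^2(X)}\le C\sqrt n$ and $\int\langle\nabla\phi,\nabla u\rangle=-\int fu$ for all such $u$.

Thus $\Delta\phi=f$ and $\|\nabla\phi\|_{L^2(B)}\le Cn$. After adding a constant, interior elliptic estimates give $|\phi|\le Cn$ on $B(x,2)$, whose image contains the support of $f$. Taking $u=\max\{\pm\phi-Cn,0\}$ shows that $|\phi|\le Cn$ everywhere. Interior estimates in $\HH$ then give $|\nabla\phi|\le Cn$ as well.

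Now let $x_k$ be the point of $[x_0,x_*]$ at integer distance $k$ from $x_0$. We have
\[
\sinh\big(d(x_k,\gamma^jx_k)/2\big)\ge\cosh k\,\sinh(|j|\ell/2)\ge|j|\ell e^k/4 .
\]
Since $\gamma$ moves $x_*$ at most $2$, it moves $x_k$ at most $2$, and so $\ell e^k\le C$. An element commuting with $\gamma$ shares its fixed points, hence preserves $K$ and lies in $\langle\gamma\rangle$. By Lemma~\ref{L:margulis}, either $n(x_k)\le P(6)$ or $n(x_k)$ counts only powers of $\gamma$. In both cases $n(x_k)\le C/(\ell e^k)$. Sum the functions $\phi$ for consecutive pairs in $x_0,x_1,\dots,x_*$, and multiply by $\ell$.
\end{proof}

\begin{lemma}\label{L:box}
Let $K'$ be a spot. The sum of $t(gx_*)^2$, over those $g\in\Gamma$ with $gK=K'$ for which $gx_*$ lies in a given box $\{|z-z_0|\le T,\ t\le T\}$, is at most an absolute constant times $T^2$.
\end{lemma}

\begin{proof}
Write $gx_*=\pi_{K'}(gw)=(z,t)$. Seen from this point, the open hemisphere centered at $gw$ lies in $U_{K'}$. By the Schwarz lemma, the hyperbolic disk of radius $1/2$ about $gw$ in $U_{K'}$ contains a visual disk of absolute radius. It therefore contains a subset of $B(z,Ct)$ of Euclidean area at least $ct^2$, with $c$ and $C$ absolute. These hyperbolic disks are disjoint.
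\end{proof}

\subsection{Counting exposed spots}

Given $\kappa$, choose one $\kappa$--shelter for each spot that has one. Let $Q=[0,1]^2$. A spot is \emph{exposed} if it meets $Q$ and is not contained in the chosen shelter of any spot that lies in the interior of $Q$. The next proof uses a sawtooth region, a standard device from the theory of Carleson measures.

\begin{proposition}\label{P:exposed}
There is a $\kappa=\kappa(m)\le1/4$ for which
\[
\sum_{K\text{ exposed}}\min\{r(K),1\}^2\le C.
\]
\end{proposition}

\begin{proof}
We choose $\epsilon=\epsilon(m)\le1/2$ at the end of the proof, and take $\kappa\le1/4$ from Proposition~\ref{P:dichotomy}. By Lemma~\ref{L:packing}, it suffices to bound the sum over a finite nonempty set $\mathcal E$ of exposed spots with $r(K)\le1$. Define
\[
\theta(z)=\min_{K\in\mathcal E}\big(r(K)+\dist(z,K)\big).
\]
This function is $1$--Lipschitz, has a positive minimum, and is at least $\dist(z,Q)$. Let $\mathcal F_A$ be the set of all spots with $r(K)\le1$ and $\min_K\theta\le Ar(K)$. It is finite by Lemma~\ref{L:packing}, and $\mathcal E\subset\mathcal F_1$. We will bound
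\[
\mathcal S=\sum_{K\in\mathcal F_1}r(K)^2.
\]

Call a spot \emph{$A$--marginal} if $r(K)\le1$ and its Euclidean convex hull contains a point $z_K$ with $r(K)/A\le\theta(z_K)\le Ar(K)$. On the disk $B(z_K,r(K)/2A)$, the function $\theta$ is comparable to $r(K)$. By Lemma~\ref{L:packing} these disks have bounded overlap, and they lie within $A+1$ of $Q$. Hence
\begin{equation}\label{E:marginal}
\sum_{K\ A\text{--marginal}}r(K)^2\le C(A).
\end{equation}
In particular, the sum of $r(K)^2$ over $\mathcal F_A$ is at most $\mathcal S+C(A)$.

There are three kinds of spots in $\mathcal F_1$. The first are those within $r(K)$ of $\partial Q$. At most $C2^k$ of them have $2^{-k-1}<r(K)\le2^{-k}$, so their contribution is bounded. All other members of $\mathcal F_1$ lie in the interior of $Q$.

The second are the remaining spots that have a shelter. The shelter contains no member of $\mathcal E$, so its center $z$ satisfies $\kappa r(K)\le\theta(z)\le2r(K)$. These spots are $1/\kappa$--marginal, and \eqref{E:marginal} applies.

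The rest are $\epsilon$--needles. Each is associated with a primitive closed geodesic of length less than $\epsilon$ on the skinning surface, and there are at most $3m/2$ of these. Fix one, and use the notation of Section~\ref{S:potential}. Choose a Lipschitz function $\varphi\colon\mathbb R\to[0,1]$ that is $0$ below $1/200$ and $1$ above $1/100$, and put
\[
\psi(z,t)=\varphi(t/\theta(z))\,\varphi(1/t).
\]
This function has compact support. Since $t^2$ is harmonic on $\HH$,
\[
\ell\int\psi\,t^2(b_{x_0}-b_{x_*})\,dV=-\int\big\langle\nabla\psi,\ t^2\nabla\Phi-\Phi\nabla t^2\big\rangle\,dV .
\]
The hyperbolic gradient of $\psi$ has absolutely bounded norm. It is supported where $\theta/200\le t\le\theta/100$ or $100\le t\le200$, over points within $200^2$ of $Q$. Also, $t^2\,dV$ is the product of Euclidean area and $dt/t$. By Lemma~\ref{L:potential}, the right side is at most an absolute constant.

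Let $K'\in\mathcal F_1$ be a needle associated with $\gamma$, and put $r=r(K')$. The corresponding axis has a highest point $(z,t)$ with $r/4\le t\le r/2$ and $\theta(z)\le2r$. On the ball of radius $3/2$ about this point we have $r/18\le t\le3$ and $\theta\le4r$, so $\psi=1$. At least $1/\ell$ translates of $x_0$ lie on the axis within $1$ of its highest point. Different needles use different elements of $\Gamma$. So each such needle contributes at least an absolute multiple of $r^2$ to $\ell\int\psi t^2b_{x_0}\,dV$.

Next suppose that the unit ball about $gx_*=(z,t)$ meets the support of $\psi$. Then $t\le200e$ and $\theta(z)\le550t$. The point lies in the convex hull of the boundary of the spot $K'=gK$, so $\dist(z,K')\le t\le r(K')$. If $r(K')\le1$, then $K'\in\mathcal F_{600}$, and all these points for $K'$ lie in a box of size $r(K')$. Otherwise $K'$ is one of boundedly many spots, and the points lie in a box of absolute size. By Lemma~\ref{L:box} and \eqref{E:marginal}, the integral $\int\psi t^2b_{x_*}\,dV$ is at most an absolute multiple of $\mathcal S+C$.

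Sum over $\gamma$, and recall that $\ell\le2\epsilon$. We obtain
\[
\mathcal S\le C(\kappa,m)+C_1m\epsilon\,\mathcal S
\]
with $C_1$ absolute. Taking $\epsilon=\min\{1/2,\,1/(2C_1m)\}$ completes the proof.
\end{proof}

\section{Bounding oscillation}\label{S:osc}

A \emph{test function} is a function $u=v\circ h$, where $v\colon\Chat\to\mathbb R$ is Lipschitz. Since $h$ is quasiconformal, $u$ is absolutely continuous on almost every line in each direction, in any Euclidean coordinate. Write $\omega(K)=\max_Ku-\min_Ku$, and define the \emph{energy} of $u$ on a set $X$ by
\[
E_u(X)=\sum_{K\cap X\ne\emptyset}\omega(K)^2.
\]

\subsection{Lower bounds for energy}

\begin{proposition}\label{P:poincare}
For every Euclidean disk $B$, the average of $|u(a)-u(b)|$ over $B\times B$ is at most $CE_u(6B)^{1/2}$. The same holds for visual disks of radius at most $1/2$.
\end{proposition}

\begin{proof}
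We first show that, for $Q=[0,1]^2$,
\begin{equation}\label{E:square}
\int_0^1|u(1+iy)-u(iy)|\,dy\le CE_u(Q)^{1/2}.
\end{equation}
List the spots meeting $Q$ as $K_1,K_2,\dots$, with diameters $r_1\ge r_2\ge\cdots$. For $0<y<1$, let $O_0$ be the open segment from $iy$ to $1+iy$. Obtain $O_j$ from $O_{j-1}$ by deleting, from each component $I$, the convex hull of $\overline I\cap K_j$. Then $O_j$ is a finite union of open intervals. Their endpoints lie in $K_1\cup\dots\cup K_j$ or are endpoints of $O_0$.

Let $n_j(y)$ be the number of components of $O_{j-1}$ whose closures meet $K_j$. By induction on $k$,
\[
|u(1+iy)-u(iy)|\le\sum_{j\le k}n_j(y)\,\omega(K_j)+\sum_{(p,q)}|u(p)-u(q)|,
\]
where $(p,q)$ runs over the components of $O_k$. For almost every $y$, the length of $O_k$ tends to zero, and so does the last sum, by absolute continuity.

Two points of $K_j$ in the closures of different components of $O_{j-1}$ have a point of an earlier spot between them. They are at least $2c_0r_j$ apart by Corollary~\ref{C:separation}, so $n_j(y)\le1+1/(2c_0)$. Moreover, $n_j$ vanishes outside a set of measure $\min\{r_j,1\}$.

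We claim that $n_j=0$ unless $K_j$ is exposed. Suppose that $K_j$ lies in the shelter of a spot $K_i$ in the interior of $Q$. Then $r_j<r_i$, so $i<j$. A point of the shelter at height $y$ lies on a segment $J\subset O_0$ that has endpoints in $K_i$ and misses $K_1,\dots,K_{i-1}$. So $J$ is either disjoint from $O_{i-1}$ or contained in one component of it. In both cases $J$ misses $O_i$. The shelter is open, so it misses $\overline{O_i}$, proving the claim. Now \eqref{E:square} follows from the Cauchy--Schwarz inequality and Proposition~\ref{P:exposed}.

By a change of coordinate, \eqref{E:square} holds for every square, with the integral replaced by an average. Let $B$ have radius $s$, and fix a vector $\xi$ with $0<|\xi|\le2s$. Tile the plane by squares having $\xi$ as a side. Apply \eqref{E:square} to each tile meeting $B$ and to its translates by $\tau\xi$, $0\le\tau\le1$. All of these lie in $6B$, so
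\[
\int_B|u(a+\xi)-u(a)|\,da\le Cs^2E_u(6B)^{1/2}.
\]
Integrating over $\xi$ proves the first statement. For the second, put the viewpoint at $(0,1)$ and the center of the disk at $0$.
\end{proof}

We pass from disks to continua by the telescoping argument of Heinonen and Koskela \cite{HK}, modified because one spot may be present at many scales. Given a spot $K$, let $\bar u$ be $u$ truncated to the interval $u(K)$, and put $u^K=u-\bar u$. Then $u^K$ is a test function that vanishes on $K$ and oscillates no more than $u$ on any spot. The function $\bar u$ oscillates by at most $\omega(K)$ on the whole sphere.

\begin{proposition}\label{P:loewner}
Fix a visual metric. Let $Z\subset\Chat$ be connected, with $\delta$--neighborhood $Z^\delta$, and let $A_0,A_1\subset Z$ be continua of diameter at least $\delta$. If $\min_{A_1}u-\max_{A_0}u\ge1/2$, then $E_u(Z^\delta)\ge c(\delta)$.
\end{proposition}

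\begin{proof}
Put $E=E_u(Z^\delta)$ and $s_k=2^{-k}\delta/12$. For $a\in Z$, let $u_k(a)$ be the average of $u$ on $B(a,s_k)$. Any two points $a,b\in Z$ are joined by a chain of boundedly many points of $Z$, with steps of length at most $s_0$. So Proposition~\ref{P:poincare} gives
\begin{equation}\label{E:chain}
|u_0(a)-u_0(b)|\le CE^{1/2}.
\end{equation}

Fix $a\in Z$, and let $A=6e^{w_0+1}$. Call a spot \emph{large at level $k$} if it meets $B(a,6s_k)$ and is not contained in $B(a,As_k)$. By Corollary~\ref{C:separation}, at most one spot is large at each level. The levels at which a given spot is large form an interval. Let $e_k(a)^2$ be the sum of $\omega(K)^2$ over the spots that meet $B(a,6s_k)$ and are not large at level $k$.

If no spot is large at level $k$, then $|u_k(a)-u_{k+1}(a)|\le Ce_k(a)$. If $K$ is large exactly at the levels $k,\dots,l$, then Proposition~\ref{P:poincare} applied to $u^K$ gives
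\[
|u_k(a)-u_{l+1}(a)|\le\omega(K)+C\sum_{j=k}^le_j(a).
\]
Here we allow $l=\infty$, with $u_\infty=u$. We have $\omega(K)\le e_{k-1}(a)$ if $k>0$, and $\omega(K)\le E^{1/2}$ if $k=0$. Therefore
\[
|u(a)-u_0(a)|\le E^{1/2}+C\sum_ke_k(a).
\]

The distance from a suitable point of $A_i$ takes every value in $[0,\delta]$ on $A_i$. Lifting Lebesgue measure by a Borel section, we get a probability measure $\mu$ on $A_i$ that gives mass at most $2s/\delta$ to each disk of radius $s$. A given spot contributes to $e_k(a)$ only when $a$ lies in a certain disk of radius $As_k$, so $\int e_k^2\,d\mu\le C2^{-k}E$. Hence some $a_i\in A_i$ has $|u(a_i)-u_0(a_i)|\le CE^{1/2}$. With \eqref{E:chain}, this gives $1/2\le CE^{1/2}$.
\end{proof}

\begin{corollary}\label{C:annulus}
Suppose that $u=0$ on a continuum $A_0$, that $u=1$ on a continuum $A_1$, and that $\omega(K)\le1/2$ for every spot. Then any round annulus crossed by both continua has width at most $C(1+E_u(\Chat))$.
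\end{corollary}

\begin{proof}
Let the annulus be $\{0\le\log|z|\le w\}$. For each integer $0\le k\le w-1$, both continua have subcontinua that lie in and cross $Z_k=\{k\le\log|z|\le k+1\}$. Consider the spots meeting $\{k-1\le\log|z|\le k+2\}$. At most one of them, say $K$, reaches $\log|z|=k+w_0+3$.

Apply Proposition~\ref{P:loewner} to $Z_k$, seen from $(0,e^k)$, and to the function $u^K$, or to $u$ if there is no such $K$. The remaining spots contribute a definite amount to $E_u(\Chat)$. On each of them, the maximum of $\log|z|$ lies in $[k-1,k+w_0+3]$. So each spot is counted for boundedly many $k$.
\end{proof}

\subsection{Upper bounds for energy}

These use only that the sets $hK$ are round. The \emph{radial function} of the annulus $\{0\le\log|z|\le w\}$ is $w^{-1}\log|z|$, truncated to $[0,1]$. The \emph{extent} of a round spot in the annulus is the length of the range of $\log|z|$ on their intersection.

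\begin{lemma}\label{L:round}
Let $u=v\circ h$.
\begin{enumerate}
\item If $v$ is $\lambda$--Lipschitz in some visual metric, then $E_u(\Chat)\le C\lambda^2$.
\item Let $v$ be the radial function of a round annulus of width $w$, and let $\lambda\ge1$. The spots $K$ for which $hK$ has extent at most $\lambda$ contribute at most $C\lambda/w$ to $E_u(\Chat)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The round spots are disjoint, and the area of each is comparable to the square of its diameter. This gives (1).

A round disk on which $\log|z|$ takes all values in $[s,s+l]$ contains a Euclidean disk with a radial diameter running from $|z|=e^s$ to $|z|=e^{s+l}$. In the metric $|dz|/|z|$, this smaller disk has area at least $c\min\{l,l^2\}$, which is at least $cl^2/\lambda$ when $l\le\lambda$. The annulus has area $2\pi w$, and a spot of extent $l$ has $\omega=l/w$. This gives (2).
\end{proof}

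\section{Bounding length}\label{S:length}

We now use $h^{-1}$ to map $\widetilde M$ into $\HH$. We begin near the boundary.

\begin{proposition}\label{P:boundary}
For each spot $K$, the map $h^{-1}\colon hU_K\to U_K$ is a quasi-isometry of hyperbolic planes with bounded constants. It is a bounded distance from an equivariant quasiconformal map of bounded dilatation.
\end{proposition}

\begin{proof}
Put $\infty$ in $K$. Let $\sigma\subset hU_K$ be a geodesic segment of length $1$. Define $v=\min\{1,d(\cdot,\sigma)/2D\}$ on $hU_K$, and $v=1$ on $hK$. By Lemma~\ref{L:diameter}, $v$ oscillates by at most $1/2$ on each round spot. It has bounded Lipschitz constant in a visual metric that makes $hU_K$ a hemisphere centered on $\sigma$.

By Lemma~\ref{L:round} and Corollary~\ref{C:annulus}, a round annulus crossed by both $h^{-1}\sigma$ and $K$ has bounded width. So the Euclidean distance from $h^{-1}\sigma$ to $K$ is at least a definite multiple of the diameter of $h^{-1}\sigma$. This connected set is then covered by boundedly many disks of bounded hyperbolic diameter. Thus $h^{-1}$ is coarsely Lipschitz.

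For the other direction, let $a\in U_K$, let $d=\dist(a,K)$, and suppose that $0<|a-b|\le d/4$. Choose a coordinate on the target of $h$ so that $hU_K$ is the upper half-plane, $ha=i$, and $hb=ie^w$ with $w>0$. Let $v$ be the radial function of $\{1\le|z|\le e^w\}$. The round spot $hK$ crosses this annulus, so all other round spots have extent at most $w_0$. By Lemma~\ref{L:round}, $E_u(U_K)\le C/w$.

The sets $\{u=0\}$ and $\{u=1\}$ are continua joining $a$ and $b$ to $K$. Each has a subcontinuum of diameter at least $d/4$ in the closed disk $Z$ of radius $d/2$ about $a$. Apply Proposition~\ref{P:loewner} from the viewpoint $(a,d)$, with an absolute $\delta$ so small that $Z^\delta\subset U_K$. It shows that $w$ is bounded. Thus $h$ is coarsely Lipschitz too.

The boundary values of $h^{-1}$ are therefore uniformly quasisymmetric. Their Douady--Earle extension \cite{DE} is equivariant and has bounded dilatation. It is a uniform quasi-isometry with the same boundary values as $h^{-1}$, and hence is a bounded distance from $h^{-1}$.
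\end{proof}

In the interior we use triples. A triple in $\Chat$ is \emph{$\delta$--spread at $y\in\widetilde M$} if, in the visual metric from $y$, its points are at least $\delta$ apart and no round spot comes within $\delta$ of two of them.

\begin{lemma}\label{L:triples}
\leavevmode
\begin{enumerate}
\item There is a $\delta_0=\delta_0(m)$ such that every $y\in\widetilde M$ has a $\delta_0$--spread triple.
\item If $\tau$ and $\tau'$ are $\delta$--spread at $y$, then the centers of $h^{-1}\tau$ and $h^{-1}\tau'$ are at most $C(\delta)$ apart.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to prove uniform bounds along a subsequ.ence of any given sequence $(M_n,h_n,y_n)$. Identify the visual spheres of the $y_n$ with $S^2$. Since $y_n\in\widetilde M_n$, each round spot is at most a hemisphere. List the round spots by decreasing radius, so that the $j$th has radius at most $C/\sqrt j$. Pass to a subsequence along which the $j$th converges for every $j$.

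By Corollary~\ref{C:separation}(1), the nondegenerate limits are pairwise disjoint closed disks. Only finitely many exceed any given size. By Moore's theorem \cite{Moo}, collapsing each to a point gives a quotient map $q$ onto a $2$--sphere, and preimages of continua under $q$ are continua. We also have the following.

\smallskip
$(*)$ \emph{If $X_0,X_1\subset S^2$ are compact and have disjoint images under $q$, then there is an $\eta>0$ such that their $\eta$--neighborhoods are disjoint and, for large $n$, no round spot meets both neighborhoods.}
\smallskip

\noindent Indeed, spots violating this for arbitrarily small $\eta$ would have radii bounded below, and so would accumulate on a limit disk meeting both sets. Applying $(*)$ to three points with distinct images proves (1).

For (2), let $\tau_n$ and $\tau_n'$ be $\delta$--spread at $y_n$, and assume that they converge. Each limit triple has three distinct images under $q$. Choose a fixed triple whose images are distinct from each other and from all of these. We can pass from $\tau_n$ to this triple, and then to $\tau_n'$, by changing one point at a time. So it suffices to compare $(a_n,b_n,p_n)$ and $(a_n,b_n,p_n')$, where the four points converge to points $a,b,p,p'$ with distinct images.

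Choose disjoint arcs joining $q(a)$ to $q(b)$ and $q(p)$ to $q(p')$. Let $X_0$ and $X_1$ be their preimages, and take $\eta$ from $(*)$. Let $A_i$ be the closed $\eta/2$--neighborhood of $X_i$, which is a continuum. Let $v$ equal $i$ on $A_i$ and $1/2$ outside the two $\eta$--neighborhoods, interpolating linearly in the distance to $X_i$. For large $n$, it oscillates by at most $1/2$ on each round spot. By Lemma~\ref{L:round} and Corollary~\ref{C:annulus}, the round annuli crossed by both $h_n^{-1}A_0$ and $h_n^{-1}A_1$ have width bounded independently of $n$.

Put $h_n^{-1}a_n=0$ and $h_n^{-1}b_n=\infty$. Then $h_n^{-1}A_0$ crosses every round annulus centered at $0$. So the ratio of $|h_n^{-1}p_n|$ to $|h_n^{-1}p_n'|$ is bounded above and below independently of $n$. The center of $(0,\infty,z)$ is an absolute distance from $(0,|z|)$, and (2) follows.
\end{proof}

For $p\in\Pi_K$, let $\hat p\in hU_K$ be the endpoint of the ray normal to $\Pi_K$ at $p$. The map $p\mapsto\hat p$ is an isometry.

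\begin{proposition}\label{P:block}
There is an equivariant map $F\colon\widetilde M\to\HH$, with bounded Lipschitz constant, that has the following properties.
\begin{enumerate}
\item If $\tau$ is $\delta$--spread at $y$, then $F(y)$ is within $C(\delta)$ of the center of $h^{-1}\tau$.
\item If $p\in\Pi_K$, then $F(p)$ is a bounded distance from $\pi_K(h^{-1}\hat p)$.
\end{enumerate}
\end{proposition}

\begin{proof}
A triple that is $\delta$--spread at $y$ is $\delta/e$--spread at all points within $1$ of $y$. Cutting a fundamental domain into small Borel sets, we can therefore choose a $\delta_0/e$--spread triple $\tau_y$ at each $y$, equivariantly and measurably. Let $F_0(y)$ be the center of $h^{-1}\tau_y$. By Lemma~\ref{L:triples}, $F_0$ satisfies (1) and sends unit balls to sets of bounded diameter.

Extend $F_0$ to $\HH$ using the nearest point projection to $\widetilde M$. Let $F(y)$ be the barycenter of the image under $F_0$ of normalized volume on $B(y,1)$. Then $F$ is a bounded distance from $F_0$. If $d(y,y')\le1$, the two image measures are supported in a set of bounded diameter and differ by at most $Cd(y,y')$ in total variation. Barycenters in $\HH$ are $1$--Lipschitz for the $L^1$--Wasserstein distance \cite[Theorem~6.3]{Stu}, so $F$ has bounded Lipschitz constant.

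For (2), take $k\in\partial(hK)$, and take $z\in hU_K$ at distance $R$ from $\hat p$, where $R>D+2$ is a large constant. By Lemma~\ref{L:diameter}, a round spot that comes near $\hat p$ or $z$ stays a definite visual distance from the other point and from $hK$. So $(\hat p,z,k)$ is $\delta$--spread at $p$ for a definite $\delta$. By Proposition~\ref{P:boundary}, we may choose $R$ so that the distance from $h^{-1}\hat p$ to $h^{-1}z$ is at least $1$, and this distance is bounded. Now apply (1) and Lemma~\ref{L:center}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:compact}]
The given map determines a discrete faithful representation $\rho$ of $\Gamma_0$, and we need a $\rho$--equivariant $L$--Lipschitz map $\widetilde M\to\HH$.

Suppose first that $\rho$ is convex cocompact. Since $M$ is acylindrical, its homotopy equivalence with the compact Kleinian manifold of $\rho$ is homotopic to a homeomorphism \cite{Joh}. By Marden's isomorphism theorem \cite{Mar}, $\rho$ is then a quasiconformal deformation of $\Gamma_0$ or of its mirror image. Proposition~\ref{P:block} applies.

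In general, $\rho$ is a limit of convex cocompact representations $\rho_n$, by the density theorem for manifolds with incompressible boundary \cite{BCM}. Let $F_n$ be the corresponding $L$--Lipschitz maps, and fix $y\in\widetilde M$. Generators of $\Gamma_0$ move $F_n(y)$ a distance bounded independently of $n$. Since $\rho$ is nonelementary, these points stay in a compact set. A subsequence of the $F_n$ converges to the required map.
\end{proof}

\section{The model map}\label{S:model}

Let $N$ and $\Sigma$ be as in Theorem~\ref{T:model}. The space $\widetilde\MM$ is a tree of spaces. It consists of \emph{blocks}, which cover the pieces, \emph{walls}, which cover the convex cores, and \emph{collars} of width $1$ between them.

The fundamental group of a piece is freely indecomposable, has infinite index in $\pi_1N$, and is not virtually a surface group. It is therefore convex cocompact, by Bonahon's tameness theorem and the covering theorem \cite{Bon,Can}. As in the last proof, the stabilizer of each block is a deformation, with its own map $h$ and its own spots.

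The stabilizer of a wall $W$ is quasifuchsian, with limit set $\Lambda_W$. The corresponding lift of $\Sigma$, together with $\Lambda_W$, separates $\HH\cup\Chat$. So the two sides of $W$ correspond to the two components of $\Chat-\Lambda_W$. For a block adjacent to $W$, the component on its own side is $U_K$, where $K$ is its spot facing $W$. Since the spots of each block are disjoint, the curves $\Lambda_W$ are pairwise disjoint and are nested according to the tree.

\subsection{The upper bound}

\begin{lemma}\label{L:upper}
There is an equivariant surjection $F\colon\widetilde\MM\to\HH$ with bounded Lipschitz constant that agrees on each block with the map of Proposition~\ref{P:block}. On each wall $W$, with its own hyperbolic metric, $F$ is biLipschitz with bounded constant, and $F(W)$ is a bounded Hausdorff distance from the convex hull of $\Lambda_W$.
\end{lemma}

\begin{proof}
Let $W$ cover the convex core of $Q_S$. The two components of the domain of discontinuity of $Q_S$ are identified conformally with the disks $hU_K$ of the two adjacent blocks. The two quasiconformal maps of Proposition~\ref{P:boundary} extend to the same equivariant homeomorphism of limit sets. Quasicircles are removable, so we obtain a conjugacy $\phi$, of bounded dilatation, from the group of $Q_S$ to the stabilizer of $W$ in $\pi_1N$.

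Such a conjugacy extends to an equivariant biLipschitz homeomorphism of $\HH$, with constant depending only on the dilatation \cite[Theorem~2.5]{McM96}. Define $F$ on $W$ to be its restriction. The statement about convex hulls follows from the stability of quasigeodesics.

Consider a collar $\Pi_K\times[0,1]$ that ends on $W$. The point $(p,1)$ is attached to the nearest point retraction of $\hat p$ to $W$. The biLipschitz extension of $\phi$ preserves centers of triples up to bounded error, and $\phi$ is a uniform quasi-isometry on each component of the domain of discontinuity. So two applications of Lemma~\ref{L:center} show that $F(p,1)$ is a bounded distance from $\pi_K(\phi\hat p)$. By Propositions~\ref{P:boundary} and~\ref{P:block}(2), this point is a bounded distance from $F(p,0)$. Extend $F$ over the collar by geodesic interpolation. Convexity of the distance function in $\HH$ bounds the Lipschitz constant.

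Making these choices equivariantly, we obtain a map $\MM\to N$ homotopic to the given homeomorphism. It has degree $\pm1$, so $F$ is onto.
\end{proof}

\subsection{The lower bound}

The restriction of $F$ to a block need not be a uniform quasi-isometric embedding for the metric of the block. Points that are far apart in the block may be sent to opposite sides of a thin convex hull. The next lemma shows that the walls account for all such shortcuts.

\begin{lemma}\label{L:star}
Let $a$ and $a'$ lie in the union of a block $B$ and its adjacent walls. If $d(F(a),F(a'))\le R$, then the distance from $a$ to $a'$ in $\widetilde\MM$ is at most $C(R)$.
\end{lemma}

\begin{proof}
Put $x=F(a)$. For a spot $K$ of $B$, let $X_K$ be the union of $\Pi_K$, its collar, and the adjacent wall. By Lemma~\ref{L:upper}, two points of $X_K$ whose images are a bounded distance apart are themselves a bounded distance apart. Also, $K$ has definite visual diameter from every point of $F(X_K)$. We may assume that $a$ and $a'$ do not lie in the same wall.

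If $a\in B$, put $A=\{a\}$. If $a$ lies in the wall belonging to $K$, put $A=\Pi_K$. Define $A'$ in the same way, and let $\sigma\subset B$ be the shortest segment from $A$ to $A'$.

\begin{claim}\label{Cl:visible}
There are $T$ and $\delta$, depending only on $R$ and $m$, such that every subsegment of $\sigma$ of length $T$ comes within $1$ of a plane $\Pi_K$ for which $K$ is $\delta$--visible from $x$.
\end{claim}

\begin{proof}
The planes perpendicular to $\sigma$ at the ends of a subsegment cut out a round annulus, whose width is the length of the subsegment. Suppose that the subsegment is at least $T_0$ from both ends of $\sigma$, where $T_0$ is a large constant. Consider the closed complementary disk of the annulus on the side of $A$. If $A=\Pi_K$, it contains $hK$. If $A=\{a\}$, it contains two points of a $\delta_0$--spread triple at $a$. In either case its preimage under $h$ is $\delta'$--visible from $x$ for a definite $\delta'$, using Proposition~\ref{P:block}(1) in the second case. The same holds on the side of $A'$. Thus, if $v$ is the radial function of the annulus and $u=v\circ h$, the continua $\{u=0\}$ and $\{u=1\}$ are $\delta'$--visible from $x$.

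Let $\lambda$ be a large constant, and put $T=\lambda^2+2T_0$. Given a subsegment of length $T$, consider the annulus of its middle part, of width $\lambda^2$. If all round spots had extent at most $\lambda$ there, Lemma~\ref{L:round} would give $E_u(\Chat)\le C/\lambda$. For large $\lambda$ this contradicts Proposition~\ref{P:loewner}.

So some $hK$ crosses a concentric subannulus of width $\lambda$. The half-space over $hK$ then comes within $1$ of the midpoint of the corresponding subsegment, and so does $\Pi_K$, because $\sigma\subset B$. Now let $u$ come from the radial function of this subannulus. All other round spots have extent at most $w_0$ in it, so $E_u(U_K)\le C/\lambda$.

Put $\delta=\delta'/20$, and suppose that $K$ is not $\delta$--visible from $x$. Let $Z$ be the complement of the open visual disk of radius $\delta'/8$ about a point of $K$. Then $Z^\delta\subset U_K$, and both $\{u=0\}$ and $\{u=1\}$ have subcontinua in $Z$ of diameter at least $\delta'/4$. For large $\lambda$ this again contradicts Proposition~\ref{P:loewner}.
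\end{proof}

Decrease $\delta$, if necessary, so that $K$ is $\delta$--visible from $x$ whenever $X_K$ contains $a$ or $a'$. Form a graph whose vertices are $\{a\}$, $\{a'\}$, and the sets $X_K$ with $K$ $\delta$--visible from $x$. Join two vertices if they contain points within $2T+3$ of each other. By Lemma~\ref{L:packing}, the number of vertices is bounded. Every point of $\sigma$ is within $T+1$ of one of these sets. So $\{a\}$ is joined to $\{a'\}$ by a simple path in the graph, which has bounded length.

Realize each edge of this path by a pair of points within $2T+3$ of each other. We claim that $F$ sends all these points a bounded distance from $x$. This is clear for the first and last edges. For an edge joining $X_K$ to $X_{K'}$, both $K$ and $K'$ have definite visual diameter from the two image points, as they do from $x$. So Corollary~\ref{C:separation}(3) applies.

The points at which the path enters and leaves each $X_K$ are therefore a bounded distance apart. Adding these distances proves the lemma.
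\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:model}]
Let $F$ be as in Lemma~\ref{L:upper}. We show that $d(a,a')$ is bounded whenever $d(F(a),F(a'))$ is bounded. After moving $a$ and $a'$ at most $1$, we may assume that each lies in a block or a wall. Put $x=F(a)$. Let $W_1,\dots,W_n$ be the walls along the path from $a$ to $a'$ in the tree, including any that contain $a$ or $a'$.

We claim that each $\Lambda_{W_i}$ has definite visual diameter from $x$. This is clear if $W_i$ contains $a$ or $a'$, so suppose that it separates them. Let $V$ be the component of $\Chat-\Lambda_{W_i}$ on the side of $a$. If $a$ lies in a wall $W$, then $V\supset\Lambda_W$. If $a$ lies in a block, then $V\supset U_K$, where $K$ is the spot of that block facing toward $W_i$. In this case $V$ contains two points of $h^{-1}\tau$, for any $\delta_0$--spread triple $\tau$ at $a$. Either way, $V$ has definite visual diameter from $x$. Using $a'$, so does the other component. The same is then true of the Jordan curve between them, as claimed.

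By Lemma~\ref{L:packing}(1), $n$ is bounded. By Lemma~\ref{L:upper}, each $W_i$ contains a point $a_i$ with $F(a_i)$ a bounded distance from $x$. Lemma~\ref{L:star} applies to each consecutive pair in $a,a_1,\dots,a_n,a'$, so $d(a,a')$ is bounded.

Finally, given any $a,b\in\widetilde\MM$, divide the geodesic from $F(a)$ to $F(b)$ into at most $d(F(a),F(b))+1$ segments of length at most $1$. Since $F$ is onto, the division points have preimages. Consecutive preimages are a bounded distance apart, so
\[
d(a,b)\le C\big(d(F(a),F(b))+1\big).\qedhere
\]
\end{proof}

\section{Large covers}\label{S:covers}

\begin{proof}[Proof of Theorem~\ref{T:covers}]
Regard $\gamma$ as an element of $\Gamma_0$ with fixed points $0$ and $\infty$, and let $\ell$ be its translation length. The quasiconformal map $f(z)=z|z|^{s-1}$ conjugates $\gamma$ to a M\"obius map of translation length $s\ell$. Choose $s>\lambda/\ell$. The Beltrami coefficient $\mu$ of $f$ is $\gamma$--invariant.

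The group $\langle\gamma\rangle$ is the centralizer of $\gamma$ in the residually finite group $\Gamma_0$. It is therefore the intersection of a decreasing sequence of finite index subgroups $\Gamma_n$. All the $\Gamma_n$ have the same domain of discontinuity $\Omega$. By proper discontinuity, any compact subset of $\Omega/\langle\gamma\rangle$ embeds in $\Omega/\Gamma_n$ for large $n$. After passing to a subsequence, choose a compact exhaustion $Z_n$ of $\Omega/\langle\gamma\rangle$ such that $Z_n$ embeds in $\Omega/\Gamma_n$.

Let $\mu_n$ be the $\Gamma_n$--invariant Beltrami coefficient that agrees with $\mu$ over $Z_n$ and vanishes off the $\Gamma_n$--orbit of that set. Since $\Omega$ has full measure, $\mu_n\to\mu$ almost everywhere, and $\|\mu_n\|_\infty\le\|\mu\|_\infty$. So the normalized solutions $f_n$ of the Beltrami equation converge to $f$. The group $f_n\Gamma_nf_n^{-1}$ gives a convex cocompact structure on the interior of a finite cover of $M$, and $f_n\gamma f_n^{-1}$ has translation length greater than $\lambda$ for large $n$.
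\end{proof}

\begin{remark}
Take $\gamma\subset\partial M$. Its length on the skinning surface is at least half its length in the $3$-manifold, and a quasiconformal map changes hyperbolic lengths by at most its dilatation. So the skinning maps of the finite covers of $M$ have images of unbounded Teichm\"uller diameter. Passing to a cover decreases neither the depth of the boundary collar nor the injectivity radius of the boundary. Hence no bound on this diameter can depend on those two quantities alone, as Kent and Minsky \cite{KM} anticipated.
\end{remark}

\end{document}
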